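# Maximal inequalities and purely exponential growth for acylindrically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finitely generated acylindrically hyperbolic group with an arbitrary finite generating set. We prove that the Hardy–Littlewood maximal operator of the word metric has weak type $(1,1)$, and that balls grow purely exponentially. Both results apply to every Cayley graph of a mapping class group or of $\mathrm{Out}(F_n)$. We also prove weak type $(1,1)$ for all right-angled Artin groups and Coxeter groups with their standard generators, and for braid groups with their Garside generators.

## 1. Introduction

Let $G$ be an infinite group with a finite symmetric generating set. Write $|g|$ for word length, $d(x,y)=|x^{-1}y|$, and $B_n,S_n$ for the ball and sphere of radius $n$ about $1$. Put
$$\omega=\lim_{n\to\infty}\frac1n\log|S_n|,\qquad Mf(x)=\sup_{r\ge0}\frac1{|B_r|}\sum_{g\in B_r}|f(xg)|.$$

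### Previous results

**The Hardy–Littlewood problem**, as formulated by Fujiwara and Nevo [FN], asks when $M$ has weak type $(1,1)$. In exponential growth, the classical cases are symmetric spaces [St], harmonic $NA$ groups [ADY] and regular trees [RT, NT].

Fujiwara and Nevo proved weak type $(1,1)$ for hyperbolic groups. For right-angled Artin, Coxeter and braid groups, with suitable word metrics, they obtained a weak-type $L(\log L)^c$ inequality. Their method assumes precise growth estimates and a form of rapid decay. Fujiwara [F] recently showed that weak type $(1,1)$ fails for certain word metrics on the lamplighter group and on $BS(1,n)$, although these metrics have purely exponential growth.

**Purely exponential growth** means $|B_n|\asymp e^{\omega n}$. It is known for non-elementary hyperbolic groups [Co] and, more generally, for non-elementary groups whose Cayley graph has a strongly contracting element [Y]. For arbitrary generating sets, Ding and Yang [DY1] proved $|B_n|\le e^{\omega n+o(n)}$ for acylindrically hyperbolic groups, with an effective error, and $|B_n|\le n^{d}e^{\omega n}$ for mapping class groups. They ask whether the polynomial factor can be removed. The general question is recorded as open in [DY2].

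### New results

In Theorems 1–3, $G$ is any finitely generated acylindrically hyperbolic group with any finite symmetric generating set. Examples are non-elementary relatively hyperbolic groups, mapping class groups of closed surfaces of genus at least two, and $\mathrm{Out}(F_n)$ for $n\ge2$; see [O].

**Theorem 1.** *The operator $M$ has weak type $(1,1)$. More generally, there is $C$ such that, for all $w\ge0$, $s>1$ and $t>0$,*
$$w(\{Mf>t\})\le\frac{Cs}{s-1}\cdot\frac1t\sum_{x\in G}|f(x)|\,M_sw(x),\qquad M_sw=(M(w^s))^{1/s}.$$

**Theorem 2.** *There is $C$ such that $e^{\omega n}\le|S_n|\le|B_n|\le Ce^{\omega n}$ for all $n\ge0$.*

**Theorem 3.**

1. *There is $p_0>1$ such that $\|f*1_{S_r}\|_p\le C_p|S_r|^{1/p}\|f\|_p$ for $1\le p<p_0$ and all $r$.*
2. *The operator $Tf(x)=\sum_y e^{-\omega d(x,y)}f(y)$ has weak type $(1,1)$.*

Part 1 is sharp up to the constant, as $f=\delta_1$ shows. Bounds of this kind for hyperbolic groups are due to Nica [N].

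**Theorem 4.** *The operator $M$ has weak type $(1,1)$ on every finitely generated right-angled Artin group or Coxeter group with its standard generators, and on every braid group with its Garside generators.*

Theorem 2 has a further consequence. Let $\mathcal C_n$ be the set of conjugacy classes meeting $B_n$. Ding and Yang [DY2] prove that $|\mathcal C_n|\asymp|B_n|/n$, and that purely exponential growth would make $\sum|\mathcal C_n|z^n$ transcendental over $\mathbb Q(z)$. We therefore obtain the following.

**Corollary 5.** *For $G$ as in Theorem 2, $|\mathcal C_n|\asymp e^{\omega n}/n$ and the conjugacy growth series is transcendental, as conjectured by Antolín and Ciobanu [AC].*

This corollary is the only result here that relies on the preprint [DY2].

### Method

We use the idea behind the weighted estimates of Ganguly, Rana and Sarkar on harmonic $NA$ groups [GRS], which goes back to [NT, ORS, AO]. One sorts the pairs $(x,y)$ at distance $r$ by their position relative to an origin. One counts each class twice, once with $x$ fixed and once with $y$ fixed, and balances the two counts against the level sets of $f$.

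In [GRS] the counts come from Gromov hyperbolicity and purely exponential growth. Our Cayley graphs need not be hyperbolic, so we measure position in an auxiliary hyperbolic space. Annuli in that space yield Theorem 2, and Proposition 6.2 supplies the two counts.

## 2. Conventions

The group $G$ acts acylindrically on a geodesic hyperbolic space $(X,\rho)$ and contains infinitely many independent loxodromic elements [O, Theorem 1.1]. In particular $\omega>0$. We use acylindricity in the following form.

**(A)** For each $a$ there is $R(a)$ such that, if $p,q,p',q'\in X$ and $\rho(p,q)\ge R(a)$, only finitely many $g$ satisfy $\rho(gp,p')\le a$ and $\rho(gq,q')\le a$.

Fix $o\in X$. Inside $\rho$ and Gromov products we write $g$ for $go$. Thus
$$\|g\|=\rho(1,g),\qquad (x|y)_z=\tfrac12\big(\rho(x,z)+\rho(y,z)-\rho(x,y)\big),\qquad (x|y)=(x|y)_1 .$$
Gromov products always refer to $\rho$. Paths and geodesics lie in the Cayley graph unless stated otherwise. Fix $\lambda\ge1$ with $\rho\le\lambda d$ on $G$. The letters $c,C$ denote positive constants that may change from line to line.

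We assume $\rho$ has been rescaled so that (H1) below holds with $\delta=1/5$. The other three facts are standard consequences.

- **(H1)** $(x|y)_z\ge\min\{(x|v)_z,(v|y)_z\}-\delta$.
- **(H2)** Every geodesic of $X$ from $x$ to $y$ passes within $(x|y)_z+2\delta$ of $z$.
- **(H3)** For $k\ge1$, $\ e^{-(x_0|x_k)_z}\le2\sum_{l=1}^k e^{-(x_{l-1}|x_l)_z}$.
- **(H4)** If a chain $x_0,\dots,x_k$ satisfies $(x_{i-1}|x_{i+1})_{x_i}\le K$ and $\rho(x_{i-1},x_i)\ge2K+1$ throughout, then $(x_0|x_k)_{x_i}\le K+1$ for all $i$.

For (H3), remove a link so that each remaining part carries at most half the sum, and use induction, (H1) twice and $e^{2\delta}<2$. For (H4), induction with (H1) gives $(x_0|x_{i+1})_{x_i}\le K+\delta$, and hence $(x_0|x_{i-1})_{x_i}>K+2\delta$. Symmetrically $(x_k|x_{i+1})_{x_i}>K+2\delta$. Now apply (H1) twice at $x_i$ to the points $x_{i-1},x_0,x_k,x_{i+1}$.

Put $\mu(g)=e^{-\omega|g|}$ and $\mu(A)=\sum_{g\in A}\mu(g)$. Since $|S_{m+n}|\le|S_m||S_n|$, Fekete's lemma gives $|S_n|\ge e^{\omega n}$.

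## 3. Purely exponential growth

We apply the familiar construction of free semigroups by inserting a loxodromic element (see, for example, [Y]). We apply it to annuli of $X$, while weighting elements by their word length.

**Lemma 3.1.** *There is $C_0$ such that $\mu\{g:\|g\|\le t\}\le C_0(t+1)$ for all $t\ge0$.*

*Proof.* Take independent loxodromics $h_1,h_2,h_3$. There is $K$ such that $(h_i^n|h_{i'}^n)\le K-\delta$ for all $n\in\mathbb Z$ and $i\ne i'$. Fix $n$ so large that the elements $f_i=h_i^n$ satisfy
$$\|f_i\|\ge\max\{2K+1,\ R(4K+4)\}.$$
For any $g$, (H1) shows that at most one $i$ has $(g^{-1}|f_i)>K$, and at most one has $(g|f_i^{-1})>K$. So some $f\in\{f_1,f_2,f_3\}$ satisfies
$$(g^{-1}|f)\le K,\qquad (g|f^{-1})\le K.\tag{3.1}$$

Fix $f$ and $j\ge2K+1$. Let $A$ be the set of $g$ satisfying (3.1) and $j\le\|g\|\le j+1$. We bound $\mu(A)$ independently of $j$.

Suppose that
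$$z=g_1fg_2f\cdots g_kf=g_1'fg_2'f\cdots g_k'f,\qquad g_i,g_i'\in A.$$
Apply (H4) to the chain $1,g_1,g_1f,g_1fg_2,\dots,z$ and to its primed version. Each $x\in\{g_1,g_1f,g_1',g_1'f\}$ then satisfies
$$(x|z)=\|x\|-(1|z)_x\ge\|x\|-K-1.$$
By (H1), any two such points satisfy
$$\rho(x,x')\le\big|\|x\|-\|x'\|\big|+2K+3.$$
The numbers $\|g_1\|,\|g_1'\|$ differ by at most $1$. By (3.1), the numbers $\|g_1f\|,\|g_1'f\|$ differ by at most $2K+1$. Hence $g_1^{-1}g_1'$ belongs to
$$H=\{h:\rho(ho,o)\le4K+4,\ \rho(hfo,fo)\le4K+4\}.$$
This set is symmetric, independent of $j$, and finite by (A).

Join distinct $g,g'\in A$ when $g^{-1}g'\in H$. The resulting graph has degrees less than $|H|$, so it can be coloured with $|H|$ colours. If $A'$ is a colour class, cancelling one factor at a time shows that $(g_1,\dots,g_k)\mapsto g_1f\cdots g_kf$ is injective on $(A')^k$. For $s>\omega$ and every $k$, therefore,
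$$\Big(\sum_{g\in A'}e^{-s(|g|+|f|)}\Big)^k\le\sum_{z\in G}e^{-s|z|}<\infty.$$
The bracket is thus at most $1$. Letting $s\downarrow\omega$ gives $\mu(A)\le|H|e^{\omega|f|}$.

So $\mu\{j\le\|g\|\le j+1\}\le C$ for all $j\ge2K+1$. Finally, fix $h$ with $\|h\|\ge4K+2$. Right multiplication by $h$ sends $\{\|g\|\le2K+1\}$ into finitely many of these annuli, and it changes $\mu$ by a bounded factor. ∎

**Proof of Theorem 2.** Put $a_n=\mu(S_n)$. Since $\|g\|\le\lambda|g|$, Lemma 3.1 gives
$$\sum_{t=0}^n a_t\le C_0\lambda(n+1).$$
Submultiplicativity gives $\sqrt{a_n}\le\sqrt{a_ta_{n-t}}\le\frac12(a_t+a_{n-t})$. Averaging over $0\le t\le n$ yields
$$a_n\le C_1:=(C_0\lambda)^2.$$
Summing a geometric series bounds $|B_n|$. ∎

Hutchcroft [H] uses this passage from averaged to pointwise bounds for self-avoiding walks.

## 4. Paths that make the same progress come close

A *height function* is a function $\phi(g)=(g|\xi)_z$ with $\xi,z\in G$. It is $\lambda$-Lipschitz for $d$. A path *crosses* $[a,b]$ if it has a vertex with $\phi\le a$ and a vertex with $\phi\ge b$. The next lemma is a form of the superlinear divergence used in [MS, Cho].

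**Lemma 4.1.** *For each $\eta>0$ there is an integer $D=D(\eta)\ge1$ with the following property. Let $\phi$ be a height function and $n\ge D$. Suppose two paths $\alpha,\beta$ of length at most $n$ cross an interval $J$ of length at least $\eta n$. Then there are vertices $u\in\alpha$, $v\in\beta$ with $d(u,v)\le D$ and $\phi(u),\phi(v)\in J$.*

*Proof.* Put $W=\max\{R(4)+4,\lambda\}$ and assume $n\ge W/\eta$. Then $J=[a,b]$ contains the windows $[a+(i-1)W,a+iW]$ for $1\le i\le k$, where $k=\lfloor\eta n/W\rfloor\ge\eta n/(2W)$.

Shorten and orient $\alpha$ so that it runs from height at most $a$ to height at least $b$. Let $\tau_i$ be the first time its height is at least $a+iW$. The subpath from time $\max\{\tau_{i-1}-1,0\}$ to time $\tau_i$ crosses the $i$th window. These subpaths have total length at most $n+k$. Do the same for $\beta$.

Some window $[s,s+W]$ is then crossed by subpaths of $\alpha$ and $\beta$ that both have length at most $\ell=\lceil4W/\eta\rceil+2$. Call their endpoints $x,x'$ and $y,y'$, in increasing order of height.

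Let $P,Q$ be the points at distances $s$ and $s+W$ from $zo$ on a geodesic of $X$ from $zo$ to $\xi o$. They exist because $0\le\phi\le\rho(z,\xi)$. For $V\in\{P,Q\}$, (H1) gives
$$(x|V)_z\ge\phi(x)-\delta,\qquad (x'|V)_z\ge\rho(z,V)-\delta,\qquad (x|x')_z\le\phi(x)+\delta.$$
The last inequality uses $\phi(x')>\phi(x)+\delta$. Hence
$$(x|x')_V=\rho(z,V)+(x|x')_z-(x|V)_z-(x'|V)_z\le3\delta.$$
By (H2), every geodesic of $X$ from $xo$ to $x'o$ passes within $1$ of both $P$ and $Q$. The same holds for $y,y'$.

For each $h\in B_\ell$ choose a geodesic of $X$ from $o$ to $ho$. Let $Z$ be a finite $1$-dense subset of their union. There are $p,q,p',q'\in Z$ such that $xp,yp'$ lie within $2$ of $P$, and $xq,yq'$ lie within $2$ of $Q$. Thus $\rho(p,q)\ge R(4)$, and $y^{-1}x$ sends $p,q$ to within $4$ of $p',q'$.

By (A), $y^{-1}x$ lies in a finite set depending only on $\eta$. So the union of the two subpaths has word diameter bounded in terms of $\eta$. Each subpath has a vertex with height in the window, since $W\ge\lambda$. ∎

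## 5. Slow elements are rare

Proposition 5.2 is due to Ding and Yang [DY2], and Lemma 5.1 is analogous to their anchored length estimate. We include short proofs, using Lemma 3.1, to keep the argument self-contained.

**Lemma 5.1.** *For each $\eta>0$ there is $L_0(\eta)$ such that, if $L\ge L_0(\eta)$ and $x_i=\gamma(iL)$, $0\le i\le k$, are points on a geodesic $\gamma$, then*
$$\sum_{i=1}^k\rho(x_{i-1},x_i)\le\rho(x_0,x_k)+\eta kL.$$

*Proof.* Assume $x_0=1$ and put $p_i=(x_{i-1}|x_i)$. The left side equals
$$\|x_k\|+2\sum_i(\|x_{i-1}\|-p_i)=\|x_k\|+2|\Omega|,$$
where $\Omega=\{(i,s):p_i<s<\|x_{i-1}\|\}$ carries counting measure times Lebesgue measure.

Given $(i,s)\in\Omega$, let $j<i$ be the largest index with $p_j<s$. It exists because $i\ge2$ and $p_1=0$. Call $(i,s)$ *heavy* if
$$\sum_{j<l<i}e^{s-p_l}>\tfrac12.$$
For fixed $s$, the ranges $j<l<i$ belonging to different $i$ are disjoint, and $p_l\ge s$ on them. So the heavy pairs have measure at most
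$$2\sum_l\int_{-\infty}^{p_l}e^{s-p_l}\,ds=2k.$$

If $(i,s)$ is not heavy, then $(x_j|x_{i-1})\ge s$. This follows from (H3) when $j<i-1$, and is immediate when $j=i-1$. Hence
$$s\in I_{ji}:=\big(\max\{p_j,p_i\},\ (x_j|x_{i-1})\big].$$
At most $2k$ pairs $(j,i)$ occur. Indeed, $p_l>\max\{p_j,p_i\}$ for $j<l<i$. So $i$ determines $j$ when $p_j\le p_i$, and $j$ determines $i$ otherwise.

We claim that $|I_{ji}|\le\eta L/8$ when $L$ is large. Suppose not, and put $\phi=(\cdot\,|x_{i-1})$ and $b=\phi(x_j)$. We have $\phi(x_i)=p_i$ and $\phi(x_{i-1})\ge b$, and (H1) gives $\phi(x_{j-1})\le p_j+\delta$. For large $L$, the $j$th and $i$th pieces of $\gamma$ therefore both cross $[b-\eta L/10,\ b-\eta L/20]$.

Lemma 4.1 gives vertices $u,v$ on these pieces with $d(u,v)\le D(\eta/20)$ and $\phi(u)\le b-\eta L/20$. Since $x_j$ lies between $u$ and $v$ on a geodesic,
$$\eta L/20\le\phi(x_j)-\phi(u)\le\lambda D(\eta/20).$$
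This fails for large $L$, which proves the claim. Thus $2|\Omega|\le4k+\eta kL/2\le\eta kL$ for large $L$. ∎

**Proposition 5.2.** *There is $\varepsilon\in(0,1]$ such that $\mu\{g\in S_n:\|g\|<\varepsilon n\}\le Ce^{-cn}$.*

*Proof.* Choose $\eta\in(0,1]$ with $3C_0C_1\eta\le1/16$, and an integer $N\ge\max\{1/\eta,L_0(\eta/4)\}$. By Lemma 3.1,
$$\sum_{L=N}^{2N}\mu\{g\in S_L:\|g\|\le\eta L\}\le3C_0\eta N.$$
Fix $L$ for which the summand is at most $3C_0\eta$, and put $\varepsilon=\eta/8$.

Let $g\in S_n$ satisfy $\|g\|<\varepsilon n$. Factor it along a geodesic as $g=g_1\cdots g_kg'$, with $|g_i|=L$ and $|g'|<L$. For large $n$,
$$\|g_1\cdots g_k\|\le\varepsilon n+\lambda L\le\eta kL/4.$$
Lemma 5.1 gives $\sum\|g_i\|\le\eta kL/2$, so at least half of the $g_i$ satisfy $\|g_i\|\le\eta L$. Summing over their possible positions, the total weight of these $g$ is at most
$$2^k(3C_0\eta)^{k/2}C_1^{k/2+1}\le C_12^{-k}.\qquad∎$$

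## 6. The two counts

Fix this $\varepsilon$. A geodesic $\gamma$ of length $r$ is *$m$-regular* if
$$\rho(\gamma(0),\gamma(t))\ge\varepsilon t\qquad(m<t\le r).$$
Let $\mathcal R_m$ be the set of endpoints of $m$-regular geodesics starting at $1$. These sets increase with $m$, and $B_m\subset\mathcal R_m$.

Let $\nu_m$ be the restriction of $\mu$ to $\{h:|h|>m,\ \|h\|<\varepsilon|h|\}$. Every $g\notin\mathcal R_m$ has a geodesic prefix in this set. Proposition 5.2 and Theorem 2 therefore give
$$\nu_m(G)\le Ce^{-cm},\qquad |S_r\setminus\mathcal R_m|\le Ce^{\omega r-cm}.\tag{6.1}$$

**Lemma 6.1.** *There are $C_2,C_3$ such that every $m$-regular geodesic $\gamma$ from $x$ to $y$, of length $r$, has the following properties.*

1. *$(\gamma(t)|y)_x\ge\varepsilon t-C_2$ for $m<t\le r$.*
2. *If $(z|y)_x\le m$ and $\phi=(\cdot\,|y)_z$, then $\phi(\gamma(t))\ge\phi(x)+\varepsilon t/2$ for $C_3(m+1)\le t\le r$.*

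*Proof.* For $l>m$ we have $(\gamma(l)|\gamma(l+1))_x\ge\varepsilon l-\lambda$. Part 1 follows from (H3), the case $t=r$ being trivial.

For part 2, put $v=\gamma(t)$. If $C_3$ is large, part 1 gives $(v|y)_x>m+\delta$, so (H1) gives $(v|z)_x\le m+\delta$. Hence, again for large $C_3$,
$$\phi(v)-\phi(x)=(v|y)_x-(v|z)_x\ge\varepsilon t-C_2-m-\delta\ge\varepsilon t/2.\qquad∎$$

Define
$$m(x,y)=\min\{m\in\mathbb Z_{\ge0}:\ x^{-1}y\in\mathcal R_m,\ (1|y)_x\le m\}.$$
In a tree, $(1|y)_x$ is the distance that the path from $x$ to $y$ travels towards the origin. So $m(x,y)$ takes the place of the annular indices in [GRS].

**Proposition 6.2.** *There are $\theta,\kappa,C>0$ such that, for every integer $r\ge0$ and real $m\ge0$:*

(a) *for each $x$, $\quad\#\{y:d(x,y)=r,\ m(x,y)\ge m\}\le Ce^{\omega r-\theta m}$;*

(b) *for each $y$, $\quad\#\{x:d(x,y)=r,\ m(x,y)\le m\}\le Ce^{\kappa m}$.*

*Proof of (a).* By Theorem 2, it suffices to count the $y$ with $m(x,y)>m$ when $m$ is a large integer. Put $g=x^{-1}y$ and $\phi=(\cdot\,|x^{-1})$, so that $\phi(g)=(1|y)_x$. By (6.1), it remains to count
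$$A=\{g\in S_r\cap\mathcal R_m:\phi(g)>m\}.$$

For $g\in A$ choose an $m$-regular geodesic $\gamma_g$ from $1$ to $g$. Put $n=\lceil2m/\varepsilon\rceil$ and $t=\min\{r,n\}$. Then $\phi(\gamma_g(t))\ge m-\delta$. This is immediate if $t=r$, and otherwise follows from Lemma 6.1(1) and (H1). Since $\phi(1)=0$, the path $\gamma_g[0,t]$ crosses $[m/3,2m/3]$. This interval has length at least $\varepsilon n/9$.

Fix $g_0\in A$ and put $D=D(\varepsilon/9)$. For every $g\in A$, Lemma 4.1 gives times $u,u'$ with
$$d(\gamma_{g_0}(u),\gamma_g(u'))\le D,\qquad \phi(\gamma_{g_0}(u))\ge m/3.$$
Thus $u\ge m/(3\lambda)$ and $|u-u'|\le D$, and so $d(\gamma_{g_0}(u),g)\le r-u+2D$. By Theorem 2,
$$|A|\le\sum_{m/(3\lambda)\le u\le r}|B_{r-u+2D}|\le Ce^{\omega r-\omega m/(3\lambda)}.$$

*Proof of (b).* It suffices to show that the set has word diameter at most $C(m+1)$. Let $x,x'$ belong to it, and let $\gamma,\gamma'$ be $m$-regular geodesics from $x,x'$ to $y$. Put $\phi=(\cdot\,|y)$, and assume by symmetry that $\phi(x')\le\phi(x)$.

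Put $D=D(\varepsilon/4)$. Let $t$ be the first time with $d(\gamma(t),\gamma'(t))\le2D$. It exists because $\gamma(r)=\gamma'(r)$. Suppose that
$$t\ge\max\{C_3(m+1),\ 8\lambda D/\varepsilon\}.$$
Lemma 6.1(2) gives $\phi(\gamma(t))\ge\phi(x)+\varepsilon t/2$, and hence $\phi(\gamma'(t))\ge\phi(x)+\varepsilon t/4$. Both $\gamma[0,t]$ and $\gamma'[0,t]$ therefore cross
$$J=[\phi(x),\ \phi(x)+\varepsilon t/4].$$

Lemma 4.1 gives $u,u'\le t$ with $d(\gamma(u),\gamma'(u'))\le D$ and $\phi(\gamma(u))\in J$. The second condition forces $u<t$. The two vertices are at distances $r-u$ and $r-u'$ from $y$, so $|u-u'|\le D$. Hence $d(\gamma(u),\gamma'(u))\le2D$, contradicting the choice of $t$.

Thus $t\le C(m+1)$, and $d(x,x')\le2t+2D\le C(m+1)$. ∎

## 7. Proofs of Theorem 1 and Theorem 3(1)

Put
$$A_rf(y)=e^{-\omega r}\sum_{x:\,d(x,y)=r}f(x).$$

**Proof of Theorem 1.** Let $f\ge0$ and $s'=s/(s-1)$. Since $|B_r|\ge e^{\omega r}$, we have $Mf\le C\sup_rA_rf$. When $f(x)>0$, define $k(x,r)$ by
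$$f(x)e^{-\omega r}=e^{-k(x,r)}.$$
We divide the pairs $(x,y)$ with $f(x)>0$ into three classes, according to $k=k(x,d(x,y))$.

*Class 1: $k<0$.* Let $E$ be the set of $y$ occurring in such pairs. For fixed $x$, these $y$ form a ball about $x$ with at most $Cf(x)$ elements, by Theorem 2. Hence
$$w(E)\le C\sum_xf(x)Mw(x)\le C\sum_xf(x)M_sw(x).$$

*Class 2: $k\ge2\kappa\,m(x,y)$.* For every $r$ and $y$, Proposition 6.2(b) bounds the contribution of these pairs to $A_rf(y)$ by
$$\sum_{m\ge0}Ce^{\kappa m}e^{-2\kappa m}=:C_4.$$

*Class 3: $0\le k<2\kappa\,m(x,y)$.* Let $U(y)$ be the sum of $f(x)e^{-\omega d(x,y)}$ over all $x$ with $(x,y)$ in this class. Fix $x$ and $r$ with $k=k(x,r)\ge0$. Let $Y$ be the set of $y$ at distance $r$ from $x$ with $(x,y)$ in the class. Hölder's inequality, Proposition 6.2(a) and Theorem 2 give
$$w(Y)\le|Y|^{1/s'}|B_r|^{1/s}M_sw(x)\le Ce^{\omega r}e^{-\theta k/(2\kappa s')}M_sw(x).$$
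As $r$ varies, $k(x,r)$ runs through an arithmetic progression with difference $\omega$. Summing over its nonnegative terms gives
$$\sum_yU(y)w(y)\le Cs'\sum_xf(x)M_sw(x).$$

We have shown that
$$\{\sup_rA_rf>C_4+1\}\subset E\cup\{U>1\}.$$
Markov's inequality and rescaling $f$ finish the proof. Taking $w=1$ gives weak type $(1,1)$. ∎

**Proof of Theorem 3(1).** Write $f*1_{S_r}=\sum_{m\ge0}P_{r,m}f$, where $P_{r,m}f(y)$ is the sum of $f(x)$ over those $x$ with $d(x,y)=r$ and $m(x,y)=m$. Proposition 6.2 says that
$$\|P_{r,m}\|_{1\to1}\le Ce^{\omega r-\theta m},\qquad \|P_{r,m}\|_{\infty\to\infty}\le Ce^{\kappa m}.$$
By interpolation,
$$\|P_{r,m}\|_{p\to p}\le Ce^{\omega r/p}\,e^{-m(\theta-\kappa(p-1))/p}.$$
This is summable in $m$ for $p<p_0:=1+\theta/\kappa$. ∎

Since $A_r$ is symmetric, duality and interpolation also give
$$\|A_r\|_{2\to2}\le Ce^{-cr}.\tag{7.1}$$
In particular, $T=\sum_rA_r$ is bounded on $\ell^2(G)$.

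## 8. Proof of Theorem 3(2)

As in potential theory, we derive the weak type estimate from a maximum principle.

By (6.1) and Proposition 6.2(a), we can fix an integer $m$ such that $\nu_m(G)\le1/2$ and
$$\#\{z:d(g,z)=r,\ m(g,z)\le m\}\ge\tfrac12e^{\omega r}\qquad\text{for all }g,r.\tag{8.1}$$
Constants may now depend on $m$.

**Lemma 8.1.** *There is $K$ such that, if $g^{-1}\in\mathcal R_m$ and $m(g,z)\le m$, then every geodesic $\gamma$ from $1$ to $z$ passes within word distance $K$ of $g$.*

*Proof.* Choose $m$-regular geodesics $\gamma^-$ from $g$ to $1$ and $\gamma^+$ from $g$ to $z$. Put $\phi=(\cdot\,|z)$, and note that $(\cdot\,|1)_z=\|z\|-\phi$. Since $(1|z)_g\le m$, Lemma 6.1(2) applies to both geodesics. For all admissible $t$ it gives
$$\phi(\gamma^+(t))\ge\phi(g)+\varepsilon t/2-C,\qquad \phi(\gamma^-(t))\le\phi(g)-\varepsilon t/2+C.$$

Put $D=D(\varepsilon/8)$. Let $t_\pm$ be the first time at which $\gamma^\pm$ is within $D$ of $\gamma$, and put $n=t_-+t_+$. Let $\alpha$ be the path of length $n$ from $\gamma^-(t_-)$ through $g$ to $\gamma^+(t_+)$. The heights $a,b$ of its endpoints satisfy $b-a\ge\varepsilon n/2-C$.

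Some subpath of $\gamma$ has its endpoints within $D$ of those of $\alpha$, and so has length at most $n+2D$. Both paths cross $J=[a+\lambda D,b-\lambda D]$. If $n$ is large, both have length at most $2n$ and $|J|\ge\varepsilon n/4$. Lemma 4.1 then gives a vertex of $\alpha$ within $D$ of $\gamma$ whose height lies in $J$. This vertex is not an endpoint of $\alpha$, contradicting the minimality of $t_\pm$. So $n$ is bounded. ∎

**Lemma 8.2 (maximum principle).** *If $F$ is finite and $T1_F\le\Lambda$ on $F$, then for every $y\in G$,*
$$\sum_{x\in F:\ x^{-1}y\in\mathcal R_m}e^{-\omega d(x,y)}\le C\Lambda.$$

*Proof.* Translate so that $y=1$. We must bound $\mu(F_0)$, where $F_0=\{g\in F:g^{-1}\in\mathcal R_m\}$.

Choose $N$ with $F\subset B_N$, and choose a geodesic $\gamma_z$ from $1$ to each $z\in B_N$. Put
$$O(g)=\{z\in B_N:d(g,\gamma_z)\le K\}.$$
For $g\in F_0$, Lemma 8.1 and (8.1) with $r=N-|g|$ give $|O(g)|\ge\frac12e^{\omega N}\mu(g)$.

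Suppose $|g|\le|g'|$ and $z\in O(g)\cap O(g')$. Then
$$d(g,g')\le|g'|-|g|+4K,\qquad d(g',z)\le N-|g'|+2K.$$
Theorem 2 therefore gives
$$|O(g)\cap O(g')|\le Ce^{\omega N}\mu(g)\,e^{-\omega d(g,g')}.$$

So the function $Z=\sum_{g\in F_0}1_{O(g)}$ satisfies
$$\|Z\|_1\ge\tfrac12e^{\omega N}\mu(F_0),\qquad \|Z\|_2^2\le C\Lambda e^{\omega N}\mu(F_0).$$
The lemma follows from $\|Z\|_1^2\le|B_N|\,\|Z\|_2^2$ and Theorem 2. ∎

Let $\mu_m=\mu1_{\mathcal R_m}$ and $T_mf(x)=\sum_g\mu_m(g)f(xg)$. Take $f\ge0$ and a finite set $E\subset\{T_mf>1\}$. Since $\langle T1_E,1_E\rangle\le\|T\|_{2\to2}|E|$, the set
$$F=\{x\in E:T1_E(x)\le2\|T\|_{2\to2}\}$$
contains at least half of $E$. Lemma 8.2 gives
$$|E|/2\le\sum_{x\in F}T_mf(x)\le C\|f\|_1.$$
Thus $T_m$ has weak type $(1,1)$.

By removing prefixes repeatedly, every $g$ can be written as $h_1\cdots h_kg'$, where $k\ge0$, $h_i\in\operatorname{supp}\nu_m$, $g'\in\mathcal R_m$, and the word lengths add. With $\nu=\sum_{k\ge0}\nu_m^{*k}$, it follows that $\mu\le\nu*\mu_m$. Hence
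$$Tf(x)\le\sum_h\nu(h)\,T_mf(xh).\tag{8.2}$$

The measure $\nu$ has mass at most $2$. It has finite first moment, because $\nu_m$ does and $\nu_m(G)\le1/2$. Distinguishing whether $\nu(h)\ge e^{-4\omega|h|}$ gives
$$\nu(h)\log\frac1{\nu(h)}\le4\omega|h|\nu(h)+e^{-2\omega|h|},$$
so $\nu$ has finite entropy.

We now use a lemma of Stein and Weiss [SW, Lemma 2.3]. Suppose $F_j\ge0$ satisfy $|\{F_j>t\}|\le1/t$ for all $t>0$, and $(c_j)$ is a probability vector with entropy $\mathcal H<\infty$. Then
$$\Big|\Big\{\sum_jc_jF_j>t\Big\}\Big|\le\frac{2(\mathcal H+2)}{t}.$$
Applied to (8.2), this shows that $T$ has weak type $(1,1)$. ∎

## 9. Proof of Theorem 4

The following lemma localizes in the radius, in the spirit of [NT].

**Lemma 9.1.** *Let $G$ and $\mu$ be as above, and let $H$ be a countable group. Let $\Gamma\le G\times H$ be finitely generated, with word balls $B_r^\Gamma$ and ball averaging operators $\mathcal B_r$. Suppose that:*

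(i) *$\|\mathcal B_r\|_{2\to2}\le Ce^{-ar}$ for some $a>0$;*

(ii) *there are probability measures $\pi_j$ on $H$, for $j\ge0$, such that $|B_r^\Gamma|^{-1}\le C\mu(g)\pi_j(h)$ whenever $(g,h)\in B_r^\Gamma$ and $2^{j-1}<r\le2^j$.*

*Then the maximal operator of $\Gamma$ has weak type $(1,1)$.*

*Proof.* Let $f\ge0$, and choose $b\ge a$ with $|B_r^\Gamma|\le e^{br}$. For each $j$, write
$$f=f1_{\{f\le1\}}+f_j'+f_j+f_j'',$$
where the last three terms are the restrictions of $f$ to the sets where its value lies in
$$(1,\ e^{a2^{j-1}}],\qquad (e^{a2^{j-1}},\ e^{b2^j}],\qquad (e^{b2^j},\ \infty).$$
We use this splitting for the radii $r\in I_j:=(2^{j-1},2^j]$. The radius $0$ is trivial, and the first term has all averages at most $1$.

All the functions $\mathcal B_rf_j''$ with $r\in I_j$ vanish outside
$$\bigcup_x\{y:|B^\Gamma_{d_\Gamma(x,y)}|\le f(x)\}.$$
This set has at most $\|f\|_1$ elements.

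By (i),
$$\sum_j\sum_{r\in I_j}\|\mathcal B_rf_j'\|_2^2\le C\sum_re^{-2ar}e^{ar}\|f\|_1\le C\|f\|_1.$$

Finally, extend $f_j$ by zero to $G\times H$. By (ii), $\sup_{r\in I_j}\mathcal B_rf_j$ is at most a constant times the function obtained by averaging $f_j$ with $\pi_j$ in the $H$ variable and then applying $T$ in the $G$ variable. The first operation preserves the $\ell^1$ norm. Theorem 3(2), applied on each copy of $G$, gives
$$|\{\sup_{r\in I_j}\mathcal B_rf_j>1\}|\le C\|f_j\|_1.$$
The intervals defining the $f_j$ have bounded overlap, so $\sum_j\|f_j\|_1\le C\|f\|_1$.

Together these estimates give $|\{\sup_r\mathcal B_rf>3\}|\le C\|f\|_1$. ∎

### Right-angled Artin and Coxeter groups

Such a group is a direct product $\Gamma=\Gamma_1\times\cdots\times\Gamma_l$ of irreducible factors, and its standard word length is the sum of their word lengths. Each factor is virtually abelian or acylindrically hyperbolic; see [O, §8], together with [CF] for Coxeter groups. If all factors are virtually abelian, the balls are doubling and the classical covering argument applies.

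Otherwise, let $G$ be a factor of maximal growth rate $\omega>0$, and let $H$ be the product of the others. Put $Z_r=\sum_{h\in B_r^H}e^{-\omega|h|}$. By Theorem 2, the corresponding sum for a single factor is comparable to $1+r$ if that factor has growth rate $\omega$, and to $1$ otherwise. Comparing $B_r^H$ with products of balls of radii $\lfloor r/l\rfloor$ and $r$ gives $Z_r\asymp(1+r)^q$ for some $q\ge0$. Moreover,
$$|B_r^\Gamma|=\sum_{h\in B_r^H}|B^G_{r-|h|}|\ge e^{\omega r}Z_r.$$
Hence (ii) holds with $\pi_j(h)=Z_{2^j}^{-1}e^{-\omega|h|}1_{\{|h|\le2^j\}}$.

In every factor, convolution with the indicator of the sphere of radius $t$ has $\ell^2$ norm at most $Ce^{(\omega-c)t}$, for some $0<c<\omega$. This follows from (7.1) for factors of growth rate $\omega$, and from the size of the sphere for the others. Thus $\|\mathcal B_r\|_{2\to2}\le C(r+1)^le^{-cr}$, which gives (i).

### Braid groups

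The braid group on two strands is $\mathbb Z$, so let $\Gamma$ be the braid group on at least three strands. Its Garside generators are the simple braids and their inverses. Its centre is $\langle\Delta^2\rangle$, and $G=\Gamma/\langle\Delta^2\rangle$ is acylindrically hyperbolic [CW]. Give $G$ the image generating set. The quotient map and the exponent sum together embed $\Gamma$ in $G\times\mathbb Z$, and for some integer $K$,
$$B_r^\Gamma\subset B_r^G\times[-Kr,Kr].\tag{9.1}$$

A braid with normal form $\Delta^ia_1\cdots a_\ell$ has word length $\max\{i+\ell,-i,\ell\}$ [Cha]. If it lies in $B_r^\Gamma$, then so does $\Delta^{i'}a_1\cdots a_\ell$ for every $-r\le i'\le0$. At least $r/2$ of these braids have the same image in $G$ as the original one. Therefore
$$|B_r^\Gamma|\ge\frac r2|B_r^G|\ge\frac r2e^{\omega r}.\tag{9.2}$$
Now (9.1) and (9.2) give (ii), with $\pi_j$ uniform on $[-K2^j,K2^j]\cap\mathbb Z$. Together with (7.1), they also give (i). Lemma 9.1 completes the proof. ∎
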